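\documentclass{article}
\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bD}{\mathbf{D}}
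\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}

\title{On the effective Lefschetz condition for Shimura varieties\\ and the algebraicity of formal vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every formal vector bundle along the boundary of a complex Shimura variety of $\Q$-rank at least $3$ is algebraic. In other words, the boundary of any normal projective compactification satisfies Grothendieck's effective Lefschetz condition. This applies to Siegel modular varieties of genus $g\geq3$, and it fails in genus $2$. It follows that formal divisors, formal rational functions and formal families of polarized varieties along the boundary are algebraic. The theorem is a nonlinear counterpart of the automatic convergence of formal modular forms proved by Bruinier--Raum, Fan and Pollack.
\end{abstract}

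\section{Introduction}

Kudla's generating series of special cycles \cite{Kud97} are defined as formal Fourier series. The proofs of their modularity in Chow groups pass through an automatic convergence theorem: a formal Fourier--Jacobi series with the symmetries of a modular form is a modular form. Such theorems were proved by Bruinier and Raum for Siegel modular forms \cite{BR15,BR24}, by Raum for Hermitian modular forms \cite{Rau26}, and by Pollack for a large class of tube domains \cite{Pol26}. Fan \cite{Fan25} explained the Siegel case as a Lefschetz theorem. He showed that for $g\geq2$ the coherent cohomological dimension of $A_{g,\Gamma}$ is at most $\dim A_{g,\Gamma}-2$, and that its boundary satisfies Grothendieck's condition $\mathrm{Lef}$.

All of these results are linear: the vector bundle is given in advance, and only its section is formal. Grothendieck's theory \cite{Gro68} has a second half, in which the bundle itself is formal.

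\begin{defn}
Let $D$ be a closed subset of an irreducible projective variety $\bar X$, and let $\hat X$ be the completion of $\bar X$ along $D$.
\begin{itemize}
\item $\mathrm{Lef}(\bar X,D)$ holds if $H^0(U,\cE)\to H^0(\hat X,\hat\cE)$ is bijective for every vector bundle $\cE$ on a Zariski neighbourhood $U$ of $D$.
\item The \emph{effective Lefschetz condition} $\mathrm{Leff}(\bar X,D)$ holds if, in addition, every vector bundle on $\hat X$ is the completion of such an $\cE$.
\end{itemize}
\end{defn}

Grothendieck proved $\mathrm{Leff}$ for ample divisors in smooth varieties of dimension at least $3$. The boundary of a Shimura variety of higher rank is far from ample, since it is contracted in the minimal compactification. We show that his theorem holds for it nevertheless, with the $\Q$-rank in place of the dimension.

We work over $\C$. Let $G$ be a $\Q$-simple adjoint group whose symmetric space $\cD$ is Hermitian, let $\Gamma\subset G(\Q)^+$ be an arithmetic subgroup, and put
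\[
X=\Gamma\backslash\cD,\qquad d=\dim X,\qquad r=\operatorname{rank}_\Q G.
\]

\begin{thm}[Theorem \ref{main}]\label{intro_main}
Assume $r\geq3$. Let $\bar X$ be any normal projective compactification of $X$, and let $D=\bar X\setminus X$. Then completion along $D$ is an equivalence of categories
\[
\{\text{reflexive coherent sheaves on $\bar X$, locally free along $D$}\}\ \xrightarrow{\ \sim\ }\ \{\text{vector bundles on $\hat X$}\},
\]
and $\mathrm{Leff}(\bar X,D)$ holds.
\end{thm}

The theorem covers the minimal and the projective toroidal compactifications, at every level. It applies to Siegel and Hilbert--Siegel modular varieties of genus at least $3$, to unitary groups of Witt index at least $3$, and to the modular varieties of type $E_7$ and $\Q$-rank $3$. The bound $r\geq 3$ cannot be lowered: Siegel modular threefolds carry formal line bundles that are not algebraic (Proposition \ref{sharp}).

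\begin{cor}[Corollaries \ref{pic} and \ref{families}]
Assume that $r\geq3$ and that $\bar X$ is smooth.
\begin{enumerate}[label=(\arabic*)]
\item $\Pic(\bar X)\cong\Pic(\hat X)$, and every effective Cartier divisor on $\hat X$ is algebraic.
\item Every formal rational function along $D$ is rational, that is, $D$ is G3 in $\bar X$.
\item Every flat family of polarized projective schemes over $\hat X$ is the completion of such a family over a Zariski neighbourhood of $D$.
\end{enumerate}
\end{cor}

For $g\geq3$, part (2) strengthens the weak G3 property of \cite{Fan25} to the G3 property of Hironaka--Matsumura \cite{HM68}.

Theorem \ref{intro_main} is the combination of two statements. In both, $r\geq3$ and $\Gamma$ is neat.

\begin{thm}[Theorem \ref{convergence}]\label{intro_conv}
Every formal vector bundle along the boundary of a smooth projective toroidal compactification with simple normal crossing boundary is the completion of a holomorphic vector bundle on an analytic neighbourhood of the boundary.
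\end{thm}

\begin{thm}[Theorem \ref{hartogs}]\label{intro_hartogs}
Every reflexive coherent analytic sheaf defined outside a compact subset of $X$ agrees, near infinity, with a reflexive coherent analytic sheaf on $X$.
\end{thm}

Both rest on an exhaustion function of $X$ whose Levi form has three positive eigenvalues near infinity. Since nothing is known in advance about the size of a formal cocycle, this function must grow only logarithmically along the boundary, and its positivity must be uniform at all corners. We construct it from reduction theory. Theorem \ref{intro_conv} is then proved by a Newton iteration. Three positive eigenvalues are not enough to solve $\dbar$ in degree $2$ near the boundary, so each step uses instead the mapping cone of the inclusion between two weighted $L^2$ complexes. For Theorem \ref{intro_hartogs}, we extend the sheaf along all Hecke translates of the exhaustion function. The extensions glue because the Tits building is simply connected.

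The closest precedent for Theorem \ref{intro_conv} is Griffiths' work on the extension problem \cite{Gri66}, which treats smooth submanifolds under curvature assumptions on the normal bundle. The use of Carleman estimates for a metric adapted to the Levi form is due to Andreotti--Vesentini \cite{AV65}. Newton iterations for the integrability of bundles appear, for example, in \cite{Web91}. The local extension theorem that we use is Siu's \cite{Siu71}. The Tits building plays the same part here as in the work of Borel--Serre \cite{BS73}.

In section 2, we collect what we need from reduction theory. In section 3, we construct the exhaustion functions. In section 4, we prove convergence. In section 5, we prove the extension theorem and deduce the main results.

\section{Heights and reduction theory}

In this section, we recall the height functions attached to rational boundary components. References are \cite[Chap.~III]{AMRT10} for boundary components and \cite[\S\S12--16]{Bor69} for reduction theory. We assume $r\geq1$. We write $\cL f$ for the Levi form of a function $f$, and we identify Hermitian forms with real $(1,1)$-forms. The symbols $\lesssim$ and $\asymp$ denote inequalities up to positive constants that do not depend on the point of $\cD$.

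The proper rational boundary components of $\cD$ fall into $r$ orbits under $G(\Q)^+$. A component $F$ has \emph{type $j$} if it is the symmetric space of a group of $\Q$-rank $r-j$. It comes with a holomorphic projection $\pi_F:\cD\to F$. The letter $Q$ always denotes a component of type $1$. Two components are \emph{incident} if one lies in the closure of the other. The components of smaller type that are incident to a given component form a projective geometry. In particular, if $Q\neq Q'$ are incident to a common component, then they are incident to a common component of type $2$.

A \emph{flag} $P=(F_1,\dots,F_r)$ consists of pairwise incident components, with $F_j$ of type $j$. Flags correspond to minimal parabolic $\Q$-subgroups, that is, to chambers of the Tits building. The relative root system is of type $C_r$ or $BC_r$. Let $2e_1,\dots,2e_r$ be the long positive roots for $P$, in decreasing order. The \emph{heights} $t_j=t_j(P):\cD\to\R_{>0}$ are the functions that transform under the stabilizer of $P$ by the characters $|2e_j|$. They are unique up to constants, and up to a constant $H_{F_j}=t_1\cdots t_j$ depends only on $F_j$. We normalize the $H_F$ equivariantly under $\Gamma$ and write $t_Q=H_Q$. Any other equivariant normalization changes the heights by bounded factors.

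\begin{ex}
In the Siegel case, a component of type $j$ is an isotropic subspace $W\subset\Q^{2g}$ of dimension $j$. Then $H_W^{-1/2}$ is the covolume of $W\cap\mathbb{Z}^{2g}$ for the Hodge norm. Thus $t_Q=|v|^{-2}$ for a primitive vector $v$, and the $t_j$ are the diagonal entries in the Jacobi decomposition of the imaginary part of the period matrix.
\end{ex}

Fix a flag $P$ and a point $x$. Put $V_{\leq j}=\ker d\pi_{F_j}\subset T^{1,0}_x\cD$. Let $V_{>j}$ be its orthogonal complement, and put $V_j=V_{\leq j}\cap V_{>j-1}$. We identify $V_{>j}$ with the tangent space of $F_j$, and we write $S_j$ for the component in $V_j$ of a tangent vector $S$.

\begin{prop}\label{local}
For a suitable multiple $\langle\,,\rangle$ of the Killing metric, the following hold.
\begin{enumerate}[label=(\arabic*)]
\item Up to a constant, $t_{j+i}$ is the pullback of the $i$-th height of the flag $(F_{j+1},\dots,F_r)$ of $F_j$.
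\item There are unit vectors $R_j\in V_j$ with $\partial\log t_j=\langle\,\cdot\,,R_j\rangle$. The sum $R_{\leq j}=R_1+\dots+R_j$ depends only on $F_j$. We write $R_Q=R_1$ when $Q=F_1$.
\item $-\cL(\log t_j)(S)\asymp|S_j|^2$. The form $\nu_j=-\cL t_j$ is semipositive, and its kernel contains $R_1,\dots,R_r$ and $V_{>j}$. We write $\nu_Q=-\cL t_Q$.
\item The subspace $V_{>1}$ is a Lipschitz function of the line $\C R_1$.
\item $\operatorname{Re}\langle R_{\leq j},R_Q\rangle\leq1$, with equality if and only if $Q$ is incident to $F_j$.
\end{enumerate}
\end{prop}

\begin{proof}
These are standard consequences of the realization of $\cD$ as a Siegel domain over $F_j$, which gives (1) directly. The roots $2e_j$ define a totally geodesic product of $r$ upper half planes through $x$. On it $t_j$ is a multiple of $\operatorname{Im}z_j$, and $R_j=2i\operatorname{Im}(z_j)\,\partial/\partial z_j$. The vector $R_{\leq j}$ is dual to $\partial\log H_{F_j}$. This gives (2).

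The function $-\log t_1$ is a multiple of a Busemann function. Its Levi form is semipositive with kernel $V_{>1}$, and it has $R_1$ as an eigenvector with eigenvalue $1$. This gives (3) for $j=1$, and the general case follows from (1). The space $V_{>1}$ is also the null space of the bisectional curvature in the direction $R_1$. That form has constant rank, which gives (4).

Finally, $R_Q$ and $R_{\leq j}$ point towards the points at infinity that correspond to $Q$ and $F_j$. The angle between two directions of given types is smallest exactly when they lie in a common Weyl chamber. This gives (5).
\end{proof}

We call a flag \emph{$C$-reduced} at $x$ if $t_{j+1}\leq Ct_j$ for $1\leq j\leq r$, where $t_{r+1}=1$. Modulo the stabilizer of the flag in $\Gamma$, this says that $x$ lies in a Siegel set. In this language, the theorems of reduction theory read as follows.

\begin{thm}[Borel, Harish-Chandra]\label{reduction}
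There is a constant $C_0$ such that every point has a $C_0$-reduced flag. Let $T_1,\dots,T_r$ be the heights of such a flag at $x$, and put $T_{r+1}=1$.
\begin{enumerate}[label=(\arabic*)]
\item Every flag satisfies $t_1\cdots t_j\lesssim T_1\cdots T_j$. A $C$-reduced flag satisfies $t_j\asymp T_j$, with constants depending on $C$.
\item $T=\max_Qt_Q$ is a continuous exhaustion function of $X$, and $T\asymp T_1$.
\item The number of $C$-reduced flags at $x$ is bounded in terms of $C$. If $T_j/T_{j+1}$ is large in terms of $C$, then they all have the same component $F_j$.
\end{enumerate}
\end{thm}

We add a superscript $F$ to the corresponding objects on a boundary component $F$, and we regard them as objects on $\cD$ by pulling back along $\pi_F$.

\begin{lemma}\label{flags}
Fix $\delta>0$ and $C$. Let $P$ and $P'$ be $C$-reduced at $x$.
\begin{enumerate}[label=(\arabic*)]
\item If $t_Q\geq\delta T$, then $Q$ followed by a $C$-reduced flag of $Q$ is $C'$-reduced, with $C'=C'(C,\delta)$.
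\item If $F$ has type $j<r$, then some $Q$ not incident to $F$ has $t_Q\gtrsim T_{j+1}$.
\item If $Q=F'_1$ is not incident to $F_j$, then $|\langle R_{\leq j}(P),R_Q\rangle-1|\geq c(C)>0$.
\item If $T_k$ is large in terms of $C$, then for $j\leq k$ the vector $R_{\leq r}(P)$ lies in the kernel of $\nu_j(P')$, and $\langle R_{\leq r}(P),R_j(P')\rangle=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The second height of the flag is $\lesssim T_1T_2/t_Q\lesssim t_Q/\delta^2$.

(2) Modulo $\Gamma$, the point $x$ lies in one of finitely many Siegel sets. So $x=ay$, where $y$ lies in a compact set and $a$ lies in a $\Q$-split torus, with $a^{2e_i}\asymp T_i$. The Weyl translates $Q^1,\dots,Q^r$ of the first component of the flag then have heights $t_{Q^i}\asymp T_i$. The first $j+1$ of them are not all incident to one component of type $j$.

(3) Suppose that this fails along a sequence $x_n$. By the Siegel property we may assume that $P$ and $P'$ are fixed, and that $x_n=a_ny_n$ as above. We may also assume that each ratio $T_i/T_{i+1}$ is bounded or tends to infinity. If all ratios are bounded, then $x_n$ is bounded, which contradicts Proposition \ref{local}(5). Otherwise let $i$ be the first index with unbounded ratio. Then $F'_i=F_i$, so $Q$ is incident to $F_i$. After moving a bounded factor into $y_n$, we may assume $a_n^{2e_1}=\dots=a_n^{2e_i}$. Then $a_n$ lies in the product of the radical and the Hermitian factor of the stabilizer of $F_i$, so it fixes $Q$. It also fixes $F_j$. Hence the inner product has the same value at $x_n$ as at $y_n$, and we reach the same contradiction.

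(4) Some ratio $T_m/T_{m+1}$ with $m\geq k$ is large, so $F_m=F'_m$. Hence $R_{\leq r}(P)\in R_{\leq m}(P')+V_{>m}(P')$, and Proposition \ref{local} applies.
\end{proof}

The next lemma singles out a normalization of the second height. In the Siegel case it is the usual one.

\begin{lemma}\label{normalization}
Let $F$ be of type $2$ and incident to $Q$. Let $\tau^*$ be the supremum of $t_{Q'}$ over all $Q'\neq Q$ incident to $F$. There is a unique constant multiple $\tau_{Q,F}$ of $H_F/H_Q$ such that $\tau^*\leq\tau_{Q,F}$, and $\tau^*/\tau_{Q,F}\to1$ uniformly as $t_Q/\tau_{Q,F}\to\infty$.
\end{lemma}

\begin{proof}
Let $Y$ be the symmetric space of the linear factor of the stabilizer of $F$, modulo dilations. It has $\Q$-rank one, and its cusps are the $Q'$ incident to $F$. The functions $b_{Q'}=\log(t_{Q'}/H_F^{1/2})$ factor through $Y$. Up to a common negative factor they are its Busemann functions. We have $t_{Q'}H_Q/H_F=\exp(b_Q+b_{Q'})$.

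Along a geodesic ray going to $Q$, the function $b_Q$ increases at the maximal speed, so $b_Q+b_{Q'}$ is nondecreasing. Since $Q'\ne Q$ is opposite to $Q$, the ray approaches a geodesic line from $Q'$ to $Q$. So the limit is a constant $c_{Q'}$, independent of the ray. On such a line there is a point where $b_Q=b_{Q'}=c_{Q'}/2$. Deep horoballs at distinct cusps are disjoint, so $c=\sup c_{Q'}$ is finite.

Put $\tau_{Q,F}=e^cH_F/H_Q$. Then $\tau^*/\tau_{Q,F}$ is lower semicontinuous and increases to $1$ along every ray going to $Q$. The convergence is uniform, because the horospheres at $Q$ are compact modulo $\Gamma$.
\end{proof}

We end this section by defining a background metric. For a flag $P$, consider the K\"ahler metric
\[
h_P=|\cdot|^2-\cL\Big(\sum_jt_j^{2/3}\Big),\qquad h_P(S)\asymp|S|^2+\sum_jt_j^{2/3}|S_j|^2 .
\]
If $P$ is $C$-reduced, then $h_P(S)\asymp|S|^2+\sum T_j^{2/3}|S_1+\dots+S_j|^2$, and only the indices with $T_j/T_{j+1}$ large need to be kept. By Theorem \ref{reduction}(3), these metrics are therefore comparable to each other. Choose a smooth function $\varrho\geq0$ that equals $1$ on $[0,C_0]$ and $0$ on $[2C_0,\infty)$, and put
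\[
h_0=\sum_P\Big(\prod_j\varrho(t_{j+1}/t_j)\Big)h_P .
\]
This is a complete $\Gamma$-invariant Hermitian metric. We denote its norm by $|\cdot|_0$. Each $h_P$ is closed and the coefficients have bounded derivatives, so $|dh_0|_0\lesssim1$. If $t_Q\geq\delta T$, then
\begin{equation}\label{h0}
h_0(S)\asymp T^{2/3}|S_1|^2+h_0^Q(S),\qquad |dt_Q|_0\lesssim T^{2/3},\qquad|\nu_Q|_0\lesssim T^{1/3}.
\end{equation}

\section{Tame exhaustion functions}

In this section, we construct exhaustion functions with up to three positive Levi eigenvalues. Each comes with a form $N$ that controls the negative part of its Levi form.

\begin{defn}
A \emph{tame pair} $(\Psi,N)$ consists of a positive function and a semipositive form on $\cD$, both smooth and $\Gamma$-invariant, such that:
\begin{itemize}
\item $\Psi\asymp T$, and $\Psi$, $N$ and each of their covariant derivatives are $O(T)$ in the invariant metric;
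\item $|d\Psi|_0\lesssim T^{2/3}$, $|N|_0\lesssim T^{1/3}$ and $|dN|_0\lesssim1$;
\item the form $\cL^+=\cL\Psi+N$ is semipositive.
\end{itemize}
The pair is \emph{$(k,\Lambda)$-positive} on a subset of $\cD$ if there is $c>0$ such that every point of the subset has a $k$-dimensional tangent subspace $E$ with
\begin{equation}\label{positive}
\cL^+\geq\Lambda N+c\,h_0\quad\text{on }E.
\end{equation}
\end{defn}

\begin{thm}\label{exhaustion}
Let $\Lambda\geq1$.
\begin{enumerate}[label=(\arabic*)]
\item If $k\leq\min(r,2)$, there is a tame pair that is $(k,\Lambda)$-positive on $\cD$.
\item If $r\geq3$, there is a tame pair that is $(3,\Lambda)$-positive and has $d\Psi\neq0$ wherever $T$ is large.
\end{enumerate}
\end{thm}

The three cases use the same construction, which we describe first. Its input is a $\Gamma$-equivariant family of tame pairs $(\Psi_Q,N_Q)$ on the components of type $1$. We also allow $\Psi_Q=N_Q=0$. It has four parameters: $\delta\leq1/4$, a large $s$, a small $\eps$, and $M\geq1$. Put $\sigma=\sqrt s$ and
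\[
y_Q=\eps\Psi_Q,\qquad f_Q=t_Q+y_Q+\sigma y_Q^2/t_Q .
\]
All sums below run over the $Q$ with $t_Q>\delta T/4$. By Lemma \ref{flags}(1), the number of terms is at most a constant $n_\delta$, and $y_Q/t_Q\lesssim\eps$. We will always have $y_Q/t_Q\leq B/s$, for a constant $B$ that is fixed before $s$. So for large $s$,
\[
t_Q\leq f_Q\leq t_Q+2y_Q\leq2t_Q,\qquad a_Q:=\frac{\partial f_Q}{\partial t_Q}\in[\tfrac12,1],\qquad b_Q:=\frac{\partial f_Q}{\partial y_Q}\in[1,2].
\]

Let $\beta$ be a smooth nondecreasing function that equals $0$ on $[0,\delta]$ and $1$ on $[2\delta,\infty)$. Put $\kappa(u)=\int_0^uv^s\beta(v)\,dv$, so that $u\kappa''\geq s\kappa'$. We define a smoothed maximum $\varphi$ of the $f_Q$ by
\[
\sum_Q\kappa(u_Q)=\kappa(1),\qquad u_Q=f_Q/\varphi .
\]
We have $(2n_\delta)^{-1/(s+1)}\leq\max u_Q\leq1$, so $T\leq\varphi\leq4T$. The terms with $t_Q\leq\delta T/2$ vanish, so $\varphi$ is smooth. Put
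\[
w_Q=\kappa'(u_Q)\Big/\sum_{Q'}u_{Q'}\kappa'(u_{Q'}).
\]
Then $1\leq\sum w_Q\leq1/\delta$. We call $Q$ \emph{active} if $w_Q>0$, and \emph{leading} if $t_Q\geq(1-1/s)T$. For a leading $Q$, the ratio $u_Q/\max u_{Q'}$ is at least $(1-1/s)/(1+2B/s)$. Hence $w_Q\geq c(\delta,B)>0$, independently of $s$. Finally, put
\[
\chi(u)=\int_0^ue^{-Mv^{-1/3}}dv,\qquad\Psi=\chi(\varphi),\qquad N=\chi'(\varphi)\sum_Qw_Q(a_Q\nu_Q+\eps b_QN_Q).
\]

\begin{lemma}
The pair $(\Psi,N)$ is tame, and
\begin{equation}\label{star}
\frac{\cL^+}{\chi'}\geq\sum_Qw_Q\Big(\eps\cL_Q^++\frac\sigma2t_Q\Big|\partial\log\frac{f_Q}{t_Q}\Big|^2+s\,t_Q\Big|\partial\log\frac{f_Q}{\varphi}\Big|^2\Big)+\frac M3T^{2/3}|\partial\log\varphi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Differentiating the equation for $\varphi$ once and twice, and using $u\kappa''\geq s\kappa'$, gives
\[
\partial\varphi=\sum w_Q\,\partial f_Q,\qquad\cL\varphi\geq\sum w_Q\big(\cL f_Q+sf_Q|\partial\log u_Q|^2\big).
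\]
A direct computation gives
\[
\cL f_Q=-a_Q\nu_Q+\eps b_Q\cL\Psi_Q+\frac{2\sigma y_Q^2}{t_Q}\Big|\partial\log\frac{y_Q}{t_Q}\Big|^2,\qquad\partial\log\frac{f_Q}{t_Q}=\frac{b_Qy_Q}{f_Q}\,\partial\log\frac{y_Q}{t_Q}.
\]
Since $\chi''/\chi'=(M/3)u^{-4/3}$, we obtain \eqref{star}. In particular $\cL^+\geq0$.

The function $\varphi$ is smooth and homogeneous of degree $1$ in boundedly many variables $t_Q,y_Q$. The functions $w_Q,a_Q,b_Q$ are smooth and homogeneous of degree $0$. So \eqref{h0} gives $|d\varphi|_0\lesssim T^{2/3}$, and the differentials of $w_Q$, $a_Q$, $b_Q$ and $\chi'(\varphi)$ have $|\cdot|_0\lesssim T^{-1/3}$. We also have $|\nu_Q|_0+|N_Q|_0\lesssim T^{1/3}$, $d\nu_Q=0$ and $|dN_Q|_0\lesssim1$. The bounds on $N$ and $dN$ follow. The bounds in the invariant metric follow from the same homogeneity.
\end{proof}

Let $Q_0$ be leading, and put $\ell_Q=\partial\log t_Q-\partial\log t_{Q_0}$. Since $w_{Q_0}\geq c(\delta,B)$, the lemma gives
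\begin{align}
\cL^+/\chi'&\geq\eps\sum w_Q\cL_Q^++c\,\sigma T\sum w_Q|\ell_Q|^2+c\,T^{2/3}|\partial\log t_{Q_0}|^2,\label{lower}\\
N/\chi'&\leq\sum w_Q(\nu_Q+2\eps N_Q),\label{upper}
\end{align}
with $c=c(\delta,B)>0$. We will use three consequences.
\begin{enumerate}[label=(\alph*)]
\item Suppose that on a subspace $E$ we have
\begin{equation}\label{goal}
\sum w_Q(\nu_Q+2\eps N_Q)\leq\frac{\eps}{2\Lambda}\sum w_Q\cL_Q^++CT\sum w_Q|\ell_Q|^2,
\end{equation}
with $C$ independent of $s$. Then $\cL^+\geq2\Lambda N$ on $E$ for large $s$. If also $\cL^+\gtrsim h_0$ on $E$, then averaging the two inequalities gives \eqref{positive}.
\item Suppose that $E=\C R_{Q_0}\oplus E'$, where $E'\subset V_{>1}$ satisfies \eqref{positive} for the pair on $Q_0$. Then $\cL^+\gtrsim h_0$ on $E$, by \eqref{lower} and \eqref{h0}.
\item After $k$ steps of the construction, starting from zero, $N$ is a nonnegative combination of forms $\nu_j(P')$ with $j\leq k$ and $P'$ a $C$-reduced flag. Here $C$ depends only on the parameters $\delta$. So if $T_k$ is large, Lemma \ref{flags}(4) shows that $R_{\leq r}(P)$ lies in the kernels of all the $\nu_Q$, $N_Q$ and $\ell_Q$, for any $C$-reduced flag $P$.
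\end{enumerate}

\begin{proof}[Proof of Theorem \ref{exhaustion}]
\emph{The case $k=1$.} Take $\Psi_Q=0$ and $\delta=1/4$. By (c), there is $T^{(1)}$, independent of $s$ and $M$, such that $N$ vanishes on $E=\C R_{\leq r}(P)$ whenever $T\geq T^{(1)}$ and $P$ is $C_0$-reduced. On this line $\cL^+\gtrsim T^{2/3}|\cdot|^2\gtrsim h_0$ by \eqref{lower}. So \eqref{positive} holds there.

Now let $T'\geq T^{(1)}$ be any constant. On $\{T\leq T'\}$ the form $N/\chi'$ is bounded independently of $s$ and $M$, while \eqref{star} gives $\tr\cL^+/\chi'\gtrsim\min(s,M)$. So for large $s$ and $M$,
\begin{equation}\label{trace}
\tr(\cL^+-\Lambda N)>0\quad\text{on }\{T\leq T'\}.
\end{equation}
This set is compact modulo $\Gamma$, so the case $k=1$ follows. At each point we fix a line $E$ satisfying \eqref{positive}, of the form $\C R_{\leq r}(P)$ if $T\geq T^{(1)}$.

\medskip
\emph{The case $k=2$.} Take $(1,4\Lambda)$-positive pairs $(\Psi_Q,N_Q)$ as just constructed, with lines $E^Q$. Put $\delta=1/4$, $\eps=K/s$ and $M=s$. The constant $K$ will be chosen before $s$. We first prove the following.
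\begin{equation}\label{claim2}
\text{If $T\geq T^{(2)}$ and $Q_0$ is any leading component, then $E=\C R_{Q_0}\oplus E^{Q_0}$ satisfies \eqref{positive}.}
\end{equation}
Here $T^{(2)}$ will not depend on $s,\eps,M$, either in this step or in the previous one.

By (a) and (b), it suffices to check \eqref{goal}. On $E$ we have $\nu_{Q_0}=0$ and $4\Lambda N_{Q_0}\leq\cL^+_{Q_0}$, which handles the term $Q_0$. Suppose that some $Q\neq Q_0$ is active. Then $T^{Q_0}\asymp T_2\asymp T$ by Theorem \ref{reduction}. So for large $T$ the vectors of $E$ have the form $S=\alpha R_{Q_0}+\alpha'R_{\leq r}(P)$, with $P$ a reduced flag through $Q_0$. By (c) and Lemma \ref{flags}(3),
\[
(\nu_Q+2\eps N_Q)(S)\lesssim T|\alpha|^2\lesssim T|\ell_Q(S)|^2 .
\]
This proves \eqref{claim2}.

It remains to treat the set $\{T\leq T^{(2)}\}$. By compactness, it suffices to show that $\cL^+-\Lambda N$ has two positive eigenvalues at each of its points. On this set $T^Q$ is bounded for all $Q$ in the sum. By \eqref{trace}, we may choose the pairs $(\Psi_Q,N_Q)$ so that $\tr(\cL_Q^+-2\Lambda N_Q)\geq c_1>0$ there. Put
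\[
\Omega=\sum w_Q\big(\eps(\cL_Q^+-2\Lambda N_Q)-\Lambda\nu_Q\big).
\]
Let $Q_0$ now be a component of largest weight. Then \eqref{star} gives the two inequalities
\begin{equation}\label{two}
(\cL^+-\Lambda N)/\chi'\geq\Omega+c\,s\sum w_Q|\partial\log f_Q|^2,\qquad(\cL^+-\Lambda N)/\chi'\geq\Omega+c\,\sigma|\partial\log t_{Q_0}|^2 .
\end{equation}
Let $\eta_Q$ be the sine of the angle between $\C R_Q$ and $\C R_{Q_0}$, and put $\mu=\sum w_Q\eta_Q^2$. We have $\partial\log f_Q=\langle\,\cdot\,,R_Q\rangle+O(\eps)$. So the second largest eigenvalue of $\sum w_Q|\partial\log f_Q|^2$ is at least $c\mu-O(\eps^2)$. The form $\Omega$ is bounded and $s\eps^2\to0$. Hence the first inequality in \eqref{two} suffices when $s\mu\geq C_1$, for a constant $C_1$ independent of $K$.

Suppose instead that $\mu\leq C_1/s$. Put $V=V_{>1}(Q_0)$. By Proposition \ref{local}(3) and (4), we have $\nu_Q=O(\eta_Q^2)$ on $\C R_{Q_0}\oplus V$, and
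\[
\tr(\Omega|_V)\geq\eps(c_1-C\sqrt\mu)-C\mu .
\]
Choose $K$ so that $c_1K\geq3CC_1$. For large $s$ the trace is then at least $c_1\eps/2$, so some unit vector $S\in V$ has $\Omega(S)\gtrsim\eps$. On $\C R_{Q_0}\oplus V$ we have $\Omega=O(\eps)$. So the second inequality in \eqref{two} shows that $\cL^+-\Lambda N$ is positive definite on $\C R_{Q_0}\oplus\C S$.

\medskip
\emph{The case $k=3$.} On each component $F$ of type $2$, choose a pair as in the case $k=1$, with lines $E^F$. From these, construct on each $Q$ a $(2,16\Lambda)$-positive pair as in the case $k=2$, using the heights $\tau_{Q,F}$ of Lemma \ref{normalization}. There are finitely many $\Gamma$-orbits of incident pairs $(Q,F)$. So one choice on each $F$ serves all $Q$, and we may use the same exponent $s'$ on all $Q$. We now take $M=B=1$ and choose, in this order, $\delta$, $s$, $\eps$ and a lower bound for $T$.

By Lemma \ref{flags}(4), we have $\partial\varphi(R_{\leq r})=\sum w_Qa_Qt_Q+O(\eps T)\neq0$. So $d\Psi\neq0$.

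Let $Q_0$ satisfy $t_{Q_0}=T$. If it is the only active component, we take $E=\C R_{Q_0}\oplus E'$, where $E'$ is a plane satisfying \eqref{positive} on $Q_0$, and we conclude by (a) and (b).

Otherwise $T_2\asymp T$ is large, so all active components are incident to a common component. Let $Q_1\neq Q_0$ have the largest $f_Q$, and hence the largest weight, among the components other than $Q_0$. Let $F$ be the component of type $2$ incident to $Q_0$ and $Q_1$. Complete $(Q_0,F)$ to a flag $P$ by a $C_0$-reduced flag of $F$, using the one that defines $E^F$ if $T^F\geq T^{(1)}$. By Lemma \ref{normalization} and Lemma \ref{flags}(2),
\begin{equation}\label{second}
\tau_{Q_0,F}\geq t_{Q_1}\geq(1-O(\eps))\max_{Q\neq Q_0}t_Q\gtrsim T_2 .
\end{equation}
By Theorem \ref{reduction}(1), the flag $P$ is therefore reduced and $t_j(P)\asymp T_j$, with constants independent of $\delta$. We take
\[
E=\C R_{\leq1}\oplus\C R_{\leq2}\oplus E^F,
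\]
and we write a vector of $E$ as $S=\alpha_1R_{\leq1}+S'$ with $S'\in\C R_{\leq2}\oplus E^F$.

Let $Q\neq Q_0$ be active and incident to $F$. Then $S'$ lies in the kernels of $\nu_Q$ and $\ell_Q$. So Lemma \ref{flags}(3) gives
\begin{equation}\label{incident}
\nu_Q(S)\lesssim T|\alpha_1|^2\lesssim T|\ell_Q(S)|^2 .
\end{equation}
Now let $Q$ be active and not incident to $F$. Then $T_3\asymp T_2\asymp T$ by Theorem \ref{reduction}(3). So $E^F$ is spanned by $R_3+\dots+R_r$, and we may write $S=\alpha_1R_{\leq1}+\alpha_2R_{\leq2}+\alpha_3R_{\leq r}$. By (c) and Lemma \ref{flags}(3),
\begin{equation}\label{nonincident}
(\nu_Q+2\eps N_Q)(S)\lesssim T(|\alpha_1|^2+|\alpha_2|^2)\lesssim T\big(|\ell_Q(S)|^2+|\ell_{Q_1}(S)|^2\big).
\end{equation}
Here $w_Q\leq w_{Q_1}$, and we also have $\nu_{Q_0}(S)=0$. So all these terms are bounded as required in \eqref{goal}. It remains to bound the terms $2\eps N_Q$ with $Q$ incident to $F$, and to show that $\cL^+\gtrsim h_0$ on $E$. There are two cases, separated by a large constant $\Delta$ that depends on $s'$ but not on $\delta$.

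\smallskip
\emph{Suppose that $T\geq\Delta T_3$.} We claim that $F$ is a leading component of $Q$ at $\pi_Q(x)$, for every $Q$ incident to $F$. By Theorem \ref{reduction}(3) applied to $Q$, this holds whenever $\tau_{Q,F}/T_3$ is large. For $Q\neq Q_0$, Lemma \ref{normalization} gives $\tau_{Q,F}\geq t_{Q_0}=T$, so the claim holds. For $Q_0$ it holds if $T_2/T_3\geq\sqrt\Delta$. Otherwise $T/T_2\geq\sqrt\Delta$. We then apply Lemma \ref{normalization} to the component $F^*$ that maximizes $\tau_{Q_0,F^*}$. For large $\Delta$ it gives
\[
\max_{Q\neq Q_0}t_Q\geq\Big(1-\frac1{2s'}\Big)\tau_{Q_0,F^*},
\]
and the claim follows from \eqref{second} for small $\eps$.

By \eqref{claim2}, the image of $\C R_{\leq2}\oplus E^F$ under $d\pi_Q$ thus satisfies \eqref{positive} on $Q$, with $16\Lambda$ in place of $\Lambda$. Hence
\[
N_Q(S)\leq2N_Q(S')+CT|\alpha_1|^2\leq\frac1{8\Lambda}\cL_Q^+(S')+CT|\alpha_1|^2\leq\frac1{4\Lambda}\cL^+_Q(S)+C'T|\alpha_1|^2 .
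\]
For $Q=Q_0$ the terms in $\alpha_1$ are absent, since $d\pi_{Q_0}$ kills $R_{\leq1}$. Together with \eqref{incident}, this proves \eqref{goal}. The bound $\cL^+\gtrsim h_0$ follows from (b).

\smallskip
\emph{Suppose that $T\leq\Delta T_3$.} By Lemma \ref{flags}(2), we can choose $\delta$ so small that some $Q_2$ not incident to $F$ has $t_{Q_2}\geq8\delta T$. Then $w_{Q_1}\geq w_{Q_2}\geq(2\delta)^s/n_\delta$. By \eqref{nonincident},
\[
\sum w_Q|\ell_Q(S)|^2\geq c(\delta,s)(|\alpha_1|^2+|\alpha_2|^2).
\]
By (c), every $Q$ in the sum has $\eps N_Q(S)\lesssim\eps T(|\alpha_1|^2+|\alpha_2|^2)$. So \eqref{goal} holds once $\eps$ is small in terms of $s$. Finally, \eqref{lower} gives
\[
\cL^+(S)\gtrsim T(|\alpha_1|^2+|\alpha_2|^2)+T^{2/3}|\alpha_1+\alpha_2+\alpha_3|^2\gtrsim h_0(S).\qedhere
\]
\end{proof}

\section{Convergence of formal vector bundles}

In this section, $\Gamma$ is neat and $\bar X$ is a \emph{good} compactification. By this we mean that $\bar X$ is smooth, that $D$ is a simple normal crossing divisor, and that $\bar X$ is obtained from a projective toroidal compactification by blowing up centres in the boundary. Let $\theta$ be the canonical section of $\cO(D)$, and fix a smooth metric with $|\theta|\leq1/2$.

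We use three standard facts about toroidal compactifications \cite[Chaps.~III, IV]{AMRT10}, \cite[\S3]{Mum77}. They persist under such blow-ups.
\begin{itemize}
\item We have $-\log|\theta|\asymp T$.
\item In local coordinates on $\bar X$, the coefficients of the invariant metric and of its inverse are $O(e^{CT})$, and so are their derivatives of any fixed order.
\item Some ample line bundle on $\bar X$ restricts to a positive power of the canonical bundle of $X$.
\end{itemize}
Comparing two metrics on this line bundle gives a function $\psi_0=O(T)$ on $X$ such that $\cL\psi_0+C|\cdot|^2$ extends to a K\"ahler metric on $\bar X$. The derivatives of $\psi_0$ are $O(e^{CT})$.

Let $(\Psi,N)$ be a tame pair that is $(k,d+2)$-positive on an open set $Y\subset X$. With $c$ as in \eqref{positive}, put
\[
h=N+\frac c{d+2}\,h_0 .
\]
This is a complete Hermitian metric with $|dh|_h\lesssim1$. With respect to $h$, all eigenvalues of $\cL\Psi$ are at least $-1$, and on $Y$ at least $k$ of them are at least $d+1$. So on $Y$, if we omit fewer than $k$ eigenvalues, the sum of the others is at least $1$.

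\begin{prop}\label{carleman}
Let $\cE$ be a smooth Hermitian bundle on a neighbourhood of the closure of $Y$ in $\bar X$, with a smooth $\dbar$-operator that need not be integrable. There are constants $C$, $p_0$ and a multiple $\psi$ of $\psi_0$ with the following property. Let $\Phi$ be a smooth convex function with $\Phi'\geq p\geq p_0$, and form norms and adjoints with $h$ and the weight $e^{2\Phi(\Psi)+\psi}$. Then
\[
p\|u\|^2\leq C\big(\|\dbar u\|^2+\|\dbar^*u\|^2\big)
\]
for all smooth $\cE$-valued $(0,j)$-forms $u$ with compact support in $Y$ and $j<k$.
\end{prop}

\begin{proof}
We use the Bochner--Kodaira--Nakano identity for Hermitian metrics \cite[Chap.~VII, \S1]{Dem12},
\[
\Delta''=\Delta'+[i\Theta^{1,1},\Lambda_h]+[D',\tau^*]-[D'',\bar\tau^*],\qquad\tau=[\Lambda_h,\partial h].
\]
It follows from the commutation relations and the Jacobi identity, so it holds for any unitary connection. Since $\tau$ is bounded, the Cauchy--Schwarz inequality gives
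\[
2\big(\|\dbar u\|^2+\|\dbar^*u\|^2\big)\geq\langle[i\Theta^{1,1},\Lambda_h]u,u\rangle-C\|u\|^2 .
\]
Here $i\Theta^{1,1}=i\Theta^{1,1}(\cE)-\cL\psi-2\cL(\Phi\circ\Psi)$. Take for $\psi$ a large multiple of $\psi_0$. Then $i\Theta^{1,1}(\cE^*)+\cL\psi+C|\cdot|^2$ is Nakano semipositive for some $C$. Since $|\cdot|^2\lesssim h$, the first two terms of the curvature contribute at least $-C\|u\|^2$. We have $\cL(\Phi\circ\Psi)\geq\Phi'\cL\Psi$. On $(0,j)$-forms, the eigenvalues of $[-\cL\Psi,\Lambda_h]$ are the sums of $d-j$ eigenvalues of $\cL\Psi$. So the last term contributes at least $2p\|u\|^2$.
\end{proof}

We will use Borel's lemma in the following form: a compatible system of smooth sections of a bundle modulo $\theta^m$, for $m\geq1$, comes from one smooth section. We first record the linear statement, which in the Siegel case is due to Fan \cite{Fan25}.

\begin{prop}\label{lef}
If $r\geq2$, then $H^0(\bar X,\cE)\cong H^0(\hat X,\hat\cE)$ for every vector bundle $\cE$ on $\bar X$.
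\end{prop}

\begin{proof}
Injectivity is clear. Lift a formal section to a smooth section $f$ on $\bar X$. Then $\dbar f=O(|\theta|^m)$ for all $m$. Apply Proposition \ref{carleman} with $k=2$, $Y=X$ and $\Phi(u)=pu$. Since $h$ is complete, the estimate in degree $1$ gives a solution of $\dbar v=\dbar f$ that is square integrable for this weight. By the estimate in degree $0$ the solution is unique, so it does not depend on $p$.

Let $f_m$ be a local holomorphic section that agrees with the formal section modulo $\theta^m$. Then $\theta^{-m}(f-v-f_m)$ is holomorphic off $D$ and locally square integrable, so it is holomorphic. Thus $f-v$ is a holomorphic section on $\bar X$ with the given completion.
\end{proof}

\begin{thm}\label{convergence}
If $r\geq3$, then every vector bundle $\mathfrak F=(\cF_m)_{m\geq1}$ on $\hat X$ is the completion of a holomorphic vector bundle on an analytic neighbourhood of $D$.
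\end{thm}

\begin{proof}
\emph{Step 1: a smooth model.} Extend the topological bundle underlying $\cF_1$ to a smooth bundle $\cV$ near $D$. The sheaves $\mathcal Hom(\cV,\cF_m\otimes C^\infty)$ are fine, and a homomorphism that is invertible at the points of $D$ is invertible modulo $\theta^m$. So there are compatible isomorphisms $\cV/\theta^m\cV\cong\cF_m\otimes C^\infty$. By Borel's lemma, there is a smooth $\dbar$-operator $A_0$ on $\cV$ that induces the $\dbar$-operator of every $\cF_m$. Its curvature $A_0^2$ vanishes to infinite order along $D$.

Take a pair as in Theorem \ref{exhaustion}(2) with $\Lambda=d+2$. Fix $R$ so large that the pair is positive on $Y=\{\Psi>R\}$ and that $\cV$ is defined near the closure of $Y$. Let $\psi$ be given by Proposition \ref{carleman} for $\End\cV$. On $\{\Psi<R+1\}$, enlarge $h$ to make $Y$ complete, and decrease $\psi$ so that this region has finite weighted volume.

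H\"older norms are taken in a fixed finite atlas of $\bar X$. Fix $\lambda$ so large that a $C^0$ bound on $e^{\lambda\Psi}u$ bounds $|u|_h$, and a $C^{1,1/2}$ bound on $e^{\lambda\Psi}u$ bounds $|A_0u|_h$ and the $C^{1,1/2}$ norm of $u$. For a given level $\rho$, put
\[
\|u\|_{l,m}=\big\|e^{\lambda\Psi+m(\Psi-\rho)}u\big\|_{C^{l,1/2}(\{\Psi\geq\rho\})} .
\]
We will choose a large $n_0$ and then a large $\rho_0\geq R+3$. We consider triples $(A,n,\rho)$, where $A$ is a smooth $\dbar$-operator on $\cV|_Y$, $n\geq n_0$ and $\rho_0\leq\rho\leq2\rho_0$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\|e^{\lambda\Psi}(A-A_0)\|_{C^{1,1/2}(Y)}\leq1$;
\item the curvature $\Theta=A^2$ satisfies $\|\Theta\|_{0,n}\leq1$;
\item there is a smooth form $b$ on $Y$ with $\|b\|_{1,n}<\infty$ such that $A+b=\gamma^{-1}A_0\gamma$ near $D$, where $\gamma$ is a $C^1$ automorphism of $\cV$ near $D$.
\end{enumerate}
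No bound on $\|b\|_{1,n}$ is assumed, and we may take $b$ to be supported near $D$. Given $n_0$, the triple $(A_0,n_0,\rho_0)$ satisfies these conditions for large $\rho_0$. We call a quantity \emph{moderate} if it is at most $Cn^Ce^{C\rho_0}$, with $C$ independent of $n_0$, $\rho_0$ and the triple.

\medskip
\emph{Step 2: an estimate for a mapping cone.} Let $d_A$ be the operator induced by $A$ on $\End\cV$-valued forms. Then $d_A^2=[\Theta,\cdot\,]$ and $d_A\Theta=0$. Let $L^j$ be the space of $\End\cV$-valued $(0,j)$-forms on $Y$ that are square integrable for the weight $e^{1.8n(\Psi-\rho)+\psi}$. Let $L'^j$ be the same space with the weight multiplied by $\zeta^2$, where
\[
\zeta=\big(1+e^{0.7n(\Psi-\rho)}\big)/K
\]
and $K\geq1$ is a constant to be chosen. Both weights are of the kind allowed in Proposition \ref{carleman}, with $p=0.9n$. Put
\[
\mathcal K^j=L'^{j+1}\oplus L^j,\qquad\bD(x,y)=\big(-d_Ax-[\Theta,y],\ x+d_Ay\big).
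\]
Then $\bD^2=0$, even though $A$ is not integrable. The inclusion $L'\to L$ has norm at most $K$. By (i) and (ii), the operators $d_A-d_{A_0}$ and $[\Theta,\cdot\,]:L\to L'$ are bounded uniformly. We claim that, for suitable $K$ and large $n_0$,
\begin{equation}\label{cone}
\|u\|\leq\|\bD u\|+\|\bD^*u\|\qquad(u\in\mathcal K^1).
\end{equation}

By completeness we may assume that $u$ is smooth with compact support. Using a fixed cutoff function, write $u=u_1+u_2$, with $u_1$ supported in $\{\Psi\leq R+3\}$ and $u_2$ in $\{\Psi\geq R+2\}$. Put $\mathcal N(u)=\|\bD u\|+\|\bD^*u\|$. Then $\mathcal N(u_i)\leq\mathcal N(u)+C\|u\|$, with $C$ independent of $K$ and $n$.

The operator $\mathbf h(x,y)=(y,0)$ satisfies $\bD\mathbf h+\mathbf h\bD=1$. It has norm at most $2/K$ on forms supported in $\{\Psi\leq\rho\}$. Hence
\[
\|u_1\|^2=\langle\mathbf hu_1,\bD^*u_1\rangle+\langle\mathbf h\bD u_1,u_1\rangle\leq\frac2K\|u_1\|\,\mathcal N(u_1).
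\]
The components of $u_2$ have degrees $2$ and $1$. So Proposition \ref{carleman} with $k=3$ gives
\[
\|u_2\|\leq Cn^{-1/2}\big(\mathcal N(u_2)+K\|u_2\|\big).
\]
Choosing first $K$ and then $n_0$ large proves \eqref{cone}.

\medskip
\emph{Step 3: the iteration.} The curvature $(A+b)^2=\Theta+d_Ab+b\wedge b$ is conjugate to $A_0^2$ near $D$. So it vanishes to infinite order, and $\Theta+d_Ab\in L'^2$. Therefore
\[
u_0=(-\Theta-d_Ab,\ b)\in\mathcal K^1,\qquad\bD u_0=(0,-\Theta).
\]
Let $u=(x,a)$ be the solution of $\bD u=(0,-\Theta)$ of least norm. Then $\bD^*u=0$, so \eqref{cone} gives $\|u\|\leq\|\Theta\|$. This is moderate by (i) and (ii). The estimate \eqref{cone} also shows that every closed element of $\mathcal K^1$ is exact. So $u_0-u=\bD(b',\xi)$ with $\bD^*(b',\xi)=0$. In particular
\begin{equation}\label{newton}
\Theta+d_Aa=-x,\qquad b-a=b'+d_A\xi .
\end{equation}

The pairs $(x,a)$ and $(b',\xi)$ satisfy first order elliptic systems, so they are smooth. Multiply each unknown by the square root of its weight. The principal part of the systems is then that of $(\dbar,\dbar^*)$ for $h$. By (i) and (ii), on $\{\Psi\geq R+2\}$ the ellipticity constants and the H\"older norms of the coefficients are $O(n^Ce^{C\Psi})$. We apply the interior Schauder estimates on balls of radius $n^{-C}e^{-C\Psi}$. This costs a factor $n^{C'}e^{C'\Psi}$, which is a moderate multiple of $e^{C'(\Psi-\rho)}$. So for large $n_0$,
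\[
\|a\|_{1,\,0.85n}+\|x\|_{1,\,1.55n}\ \text{ is moderate},\qquad\|\xi\|_{1,\,0.85n}+\|b'\|_{1,\,1.55n}<\infty .
\]

Put $n'=1.5n$ and $\rho'=\rho+\rho_0/\sqrt n$. Let $\eta$ be a cutoff function of $\Psi$, with derivatives bounded by powers of $n$, that equals $0$ for $\Psi\leq(\rho+\rho')/2$ and $1$ for $\Psi\geq\rho'$. Put $A'=A+\eta a$. For large $n_0$, any moderate quantity becomes smaller than $1/n$ after multiplication by $e^{-0.4\sqrt n\rho_0}$. Hence
\begin{equation}\label{increment}
\|e^{\lambda\Psi}(A'-A)\|_{C^{1,1/2}(Y)}\leq1/n .
\end{equation}
On $\{\Psi\geq\rho'\}$ we have $A'^2=a\wedge a-x$ by \eqref{newton}, and $\|a\wedge a-x\|_{0,\,1.55n}$ is moderate. Passing from the level $\rho$ to $\rho'$ gains a factor $e^{-1.5\sqrt n\rho_0}$. So $(A',n',\rho')$ satisfies (ii).

Near $D$ the endomorphism $1-\xi$ is invertible, and \eqref{newton} gives
\[
(1-\xi)^{-1}(A+b)(1-\xi)=A'+b'-(1-\xi)^{-1}\big(\xi\,d_A\xi+[b,\xi]\big).
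\]
Since $d_A\xi=b-a-b'$, the form added to $A'$ on the right has finite norm $\|\cdot\|_{1,n'}$ near $D$. This is (iii).

We iterate, starting from $(A_0,n_0,\rho_0)$, and obtain triples $(A_i,n_i,\rho_i)$ with $n_i=1.5^in_0$. For large $n_0$ we have $\sum n_i^{-1/2}\leq1$. So $\rho_i\leq2\rho_0$, and (i) persists by \eqref{increment}.

\medskip
\emph{Step 4: the limit.} By \eqref{increment}, the $A_i$ converge to an operator $A_\infty$ that is of class $C^{1,1/2}$ across $D$. By (ii), we have $A_\infty^2=0$ near $D$. The Koszul--Malgrange integrability theorem holds in this regularity (see \cite{NW63}). So $A_\infty$ defines a holomorphic bundle $\cF$ near $D$, with $C^1$ holomorphic frames. Near $D$, summing the corrections and using (iii) gives
\[
\gamma_i^{-1}A_0\gamma_i-A_\infty=O(e^{-0.85n_i\Psi}).
\]
Given $m$, this is $O(|\theta|^m)$ for large $i$.

Lift a local frame of $\cF_m$ to a smooth frame $e$ of $\cV$. Let $Z$ be the matrix of $\gamma_i^{-1}e$ in a holomorphic frame of $\cF$. Then $Z$ is invertible and $\dbar Z=O(|\theta|^m)$. The form $\theta^{-m}\dbar Z$ is bounded and closed, so locally it equals $\dbar v$ with $v$ bounded. Thus $Z-\theta^mv$ is holomorphic. Modulo $\theta^m$, it is the only holomorphic matrix that differs from $Z$ by $O(|\theta|^m)$. So these matrices glue to an isomorphism $\cF_m\cong\cF/\theta^m\cF$.

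The spaces $\operatorname{Hom}(\cF_m,\cF/\theta^m\cF)$ are finite dimensional, so they satisfy the Mittag-Leffler condition. Hence some isomorphism at level $1$ lifts to a compatible system, and this system is an isomorphism $\mathfrak F\cong\hat\cF$.
\end{proof}

\section{Main results}

In this section, we extend sheaves from a neighbourhood of the boundary to all of $X$, and then prove the results stated in the introduction. Reflexive sheaves are always coherent. The following is the main theorem of \cite{Siu71}, in the case of reflexive sheaves.

\begin{thm}[Siu]\label{siu}
Let $B'\subset\C^{d-2}$ and $B''\subset\C^2$ be polydiscs. Let $U\subset B'$ be open and nonempty, and let $W\subset B''$ be the complement of a smaller closed concentric polydisc. Then every reflexive analytic sheaf on $(B'\times W)\cup(U\times B'')$ extends to a reflexive sheaf on $B'\times B''$.
\end{thm}

\begin{cor}\label{sweep}
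Let $Y$ be a complex manifold, and let $\Psi:Y\to(R,\infty)$ be a proper smooth submersion whose Levi form has at least three positive eigenvalues everywhere. Then for every $c>R$, restriction from $Y$ to $\{\Psi>c\}$ is an equivalence between the categories of reflexive sheaves.
\end{cor}

\begin{proof}
A reflexive sheaf is locally the kernel of a map between free sheaves. So its sections, like holomorphic functions, extend uniquely across the level sets of $\Psi$ from above. The level sets are compact, so applying this to $\mathcal Hom$ sheaves gives full faithfulness. It also shows that local extensions of a sheaf glue along a level set. By continuity in $c$, it remains to extend a sheaf $\cG$ from $\{\Psi>c\}$ across one point of $\{\Psi=c\}$.

The Levi form has two positive eigenvalues on $\ker\partial\Psi$. So we can choose coordinates $(w,z)\in\C^{d-2}\times\C^2$ centred at the point, with $w_1$ the Levi polynomial of $\Psi$, such that $\Psi$ is strictly convex in $z$ and $\Psi(0,z)>c$ for $z\neq0$. Then $\{\Psi>c\}$ contains a figure as in Theorem \ref{siu}. We obtain a reflexive sheaf $\cG'$ on $B'\times B''$ and an isomorphism $\cG'\cong\cG$ over $B'\times W$. In each slice $\{w\}\times B''$ the sublevel sets of $\Psi$ are strictly convex. So Hartogs' theorem with parameters extends the isomorphism to all of $(B'\times B'')\cap\{\Psi>c\}$.
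\end{proof}

\begin{thm}\label{hartogs}
Assume that $r\geq3$ and that $\Gamma$ is neat. Then every reflexive analytic sheaf $\cG$ defined outside a compact subset of $X$ agrees, near infinity, with a reflexive analytic sheaf on $X$.
\end{thm}

\begin{proof}
Take $\Psi$ as in Theorem \ref{exhaustion}(2). Fix $R$ such that $\Psi$ is a submersion with three positive Levi eigenvalues on $\{\Psi>R\}$. We regard $\cG$ as a $\Gamma$-equivariant sheaf on a superlevel set of $\Psi$ in $\cD$.

\medskip
\emph{Step 1: Hecke translates.} For $\gamma\in G(\Q)^+$ put $\Psi_\gamma=\Psi\circ\gamma^{-1}$. Translation by $\gamma$ only changes the normalization of the heights, so $\Psi_\gamma\asymp\Psi$. Apply Corollary \ref{sweep} to $\Psi_\gamma$, on the quotient by $\Gamma\cap\gamma\Gamma\gamma^{-1}$. The germ of $\cG$ at infinity extends uniquely to a reflexive sheaf $\cG_\gamma$ on $\{\Psi_\gamma>R\}\subset\cD$. The family $(\cG_\gamma)$ is equivariant under left multiplication by $\Gamma$.

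Let $\mathcal B\subset G(\mathbb A_f)$ be a compact symmetric subset containing $1$, to be specified in Step 2. We call $\gamma$ and $\gamma'$ \emph{close} if $\gamma^{-1}\gamma'\in\mathcal B$. The set $\mathcal B\cap G(\Q)^+$ meets only finitely many cosets of $\Gamma$. So $\Psi_\gamma\leq C_2\Psi_{\gamma'}$ for all close pairs, with a single constant $C_2\geq1$. We call $\gamma$ \emph{deep at $x$} if $\Psi_\gamma(x)>C_2^2R$.

If $\gamma$ and $\gamma'$ are close, then $\cG_\gamma$ and $\cG_{\gamma'}$ are both defined on $\{\Psi_\gamma>C_2R\}$. By Corollary \ref{sweep}, their identification at infinity extends uniquely to this set. Thus, if $\gamma$ and $\gamma'$ are close and deep at $x$, there is a canonical isomorphism $\cG_\gamma\cong\cG_{\gamma'}$ near $x$. For three pairwise close elements that are deep at $x$, these isomorphisms satisfy the cocycle condition. Indeed they are all defined on $\{\Psi_\gamma>C_2^2R\}$, and the condition holds at infinity.

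\medskip
\emph{Step 2: a sheaf for each chamber.} Fix a flag $P_0=(F_1,\dots,F_r)$ and a maximal $\Q$-split torus in its stabilizer. For each $j$, let $a_j$ be the value at $2$ of the sum of the coroots of $2e_1,\dots,2e_j$. Then $a_j$ multiplies $t_1(P_0)$ by $4$. It centralizes the standard Levi factor of the stabilizer of $F_j$, and it acts on the positive root spaces by nonnegative powers of $2$. For $\mathbf n\in\mathbb N^r$ put $a^{\mathbf n}=\prod a_j^{n_j}$ and $|\mathbf n|=\sum n_j$.

Choose a finite union $\mathcal C\subset G(\Q)^+$ of cosets $\Gamma k$ such that every flag is $kP_0$ for some $k\in\mathcal C$. It is relatively compact in $G(\mathbb A_f)$. Put $\gamma(k,\mathbf n)=ka^{-\mathbf n}$. Then
\begin{equation}\label{deep}
\Psi_{\gamma(k,\mathbf n)}(x)\gtrsim t_{F_1}(a^{\mathbf n}k^{-1}x)\asymp4^{|\mathbf n|}\,t_{kF_1}(x).
\end{equation}
Suppose that $kF_j=k'F_j$ for all $j$ in the support of $\mathbf n$. Then $k^{-1}k'$ lies in the parabolic subgroup that fixes these $F_j$. Conjugation by $a^{\mathbf n}$ fixes its Levi component and multiplies the coordinates of its unipotent component by integers. So $a^{\mathbf n}k^{-1}k'a^{-\mathbf n}$ stays in a fixed compact subset of $G(\mathbb A_f)$. We can therefore choose $\mathcal B\supset\mathcal C$ so that, in this situation, $\gamma(k,\mathbf n)$ is close to $\gamma(k',\mathbf n')$ whenever $\max_j|n_j-n'_j|\leq1$.

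Fix $k$ and a relatively compact open subset of $\cD$. By \eqref{deep}, there is $m$ such that $\gamma(k,\mathbf n)$ is deep on this subset for all $|\mathbf n|\geq m$. The cubical complex spanned by these $\mathbf n$ is connected and simply connected, because translation in the direction $(1,\dots,1)$ moves it into a full orthant. So Step 1 identifies all the sheaves $\cG_{\gamma(k,\mathbf n)}$ with each other on the subset. Exhausting $\cD$, we obtain a reflexive sheaf $\cG^k$ on all of $\cD$.

\medskip
\emph{Step 3: gluing over the building.} Suppose that the set $J=\{j:kF_j=k'F_j\}$ is nonempty. Comparing $\gamma(k,\mathbf n)$ with $\gamma(k',\mathbf n)$, for large $\mathbf n$ supported on $J$, gives an isomorphism $\cG^k\cong\cG^{k'}$. It does not change under a unit step of $\mathbf n$, so it does not depend on $\mathbf n$. These isomorphisms satisfy the cocycle condition for any three chambers with a common vertex.

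Consider the covering of the Tits building by the closed chambers $kP_0$, $k\in\mathcal C$. Its nonempty intersections are simplices, so its nerve is homotopy equivalent to the building. By the Solomon--Tits theorem \cite{Sol69}, the building is a wedge of spheres of dimension $r-1\geq2$ up to homotopy. So the nerve is connected and simply connected. Hence all the $\cG^k$ are canonically identified with one sheaf $\cG^\natural$ on $\cD$. The construction is equivariant under $\Gamma$, so $\cG^\natural$ descends to $X$.

It remains to compare $\cG^\natural$ with $\cG$ at a point $x$ where $T$ is large. Choose $k$ such that $kP_0$ is $2C_0$-reduced near $x$. By \eqref{deep}, all the $\gamma(k,\mathbf n)$ are deep at $x$, including $\gamma(k,0)=k$. Moreover $k$ is close to $1$. This gives an isomorphism $\cG^\natural\cong\cG^k\cong\cG_k\cong\cG_1=\cG$ near $x$. If $k'$ is another choice, then the set $J$ is nonempty by Theorem \ref{reduction}(3). The isomorphism $\cG^k\cong\cG^{k'}$ can then be computed at $\mathbf n=0$, so $k$ and $k'$ give the same result. These local isomorphisms therefore glue, and they are $\Gamma$-equivariant.
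\end{proof}

We now return to an arbitrary arithmetic group $\Gamma$.

\begin{thm}\label{main}
Assume $r\geq3$, and let $\bar X$ be any normal projective compactification of $X$. Then completion is an equivalence from the category of reflexive sheaves on $\bar X$ that are locally free along $D$ to the category of vector bundles on $\hat X$. Moreover $\mathrm{Leff}(\bar X,D)$ holds.
\end{thm}

\begin{proof}
Choose a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index, and put $H=\Gamma/\Gamma'$. By equivariant resolution of indeterminacies, $\Gamma'\backslash\cD$ has a good compactification $\bar X'$ with an action of $H$ and an invariant morphism $\pi:\bar X'\to\bar X$. Its boundary is $\pi^{-1}(D)$. By normality $(\pi_*\cO_{\bar X'})^H=\cO_{\bar X}$. By the theorem on formal functions, the functor $\pi_*(\cdot)^H$ commutes with completion. Hence Proposition \ref{lef} holds for $\bar X$ as well.

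Let $\cE$ be a reflexive sheaf on a Zariski neighbourhood $U$ of $D$. Dualizing a presentation of $\cE^\vee$ gives an exact sequence $0\to\cE\to\cE_1|_U\to\cE_2|_U$, where $\cE_1$ and $\cE_2$ are vector bundles on $\bar X$. The maps
\[
H^0(\bar X,\cE_i)\to H^0(U,\cE_i)\to H^0(\hat X,\hat\cE_i)
\]
are injective and their composite is bijective. Therefore $H^0(U,\cE)\cong H^0(\hat X,\hat\cE)$. This proves $\mathrm{Lef}(\bar X,D)$. Applied to $\mathcal Hom$ sheaves, it also proves full faithfulness. The same holds on $\bar X'$.

Let $\mathfrak F$ be a vector bundle on $\hat X$. By Theorem \ref{convergence}, $\hat\pi^*\mathfrak F$ is the completion of a holomorphic bundle near the boundary of $\bar X'$. By Theorem \ref{hartogs}, after shrinking the neighbourhood, this bundle extends to a reflexive analytic sheaf $\cF'$ on $\bar X'$. By GAGA, $\cF'$ is algebraic, and so is the isomorphism of its completion with $\hat\pi^*\mathfrak F$. By full faithfulness, $\cF'$ is $H$-equivariant. The coherent sheaf $(\pi_*\cF')^H$ has completion $(\hat\pi_*\hat\pi^*\mathfrak F)^H=\mathfrak F$. So it is locally free along $D$, and its double dual is the required sheaf.
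\end{proof}

\begin{cor}\label{pic}
Assume that $r\geq3$ and that $\bar X$ is smooth. Then $\Pic(\bar X)\cong\Pic(\hat X)$, every effective Cartier divisor on $\hat X$ is the completion of a divisor on $\bar X$, and $D$ is G3 in $\bar X$.
\end{cor}

\begin{proof}
A reflexive sheaf of rank one on a smooth variety is a line bundle, which gives the first statement. An effective Cartier divisor is a line bundle with a section, which gives the second. The local rings of $\hat X$ are regular, so the ideal of denominators of a formal rational function is invertible. The function is therefore a quotient of two sections of a line bundle on $\hat X$, and these are algebraic.
\end{proof}

\begin{cor}\label{families}
Assume $r\geq3$. Let $f:\mathfrak Y\to\hat X$ be a flat proper adic morphism of formal schemes, with a relatively ample line bundle $\mathfrak L$. Then $(\mathfrak Y,\mathfrak L)$ is the completion of a flat polarized projective family over a Zariski neighbourhood of $D$.
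\end{cor}

\begin{proof}
For large $m$, the sheaves $\mathfrak E_m=f_*\mathfrak L^m$ are vector bundles. Fix such an $m$ for which $\mathfrak Y$ embeds in $\mathbb P(\mathfrak E_m)$. For large $l$, the image is cut out by the kernel of the surjection $\operatorname{Sym}^l\mathfrak E_m\to\mathfrak E_{lm}$. By Theorem \ref{main}, these bundles and this map are defined on a Zariski neighbourhood of $D$. They define a projective family with completion $\mathfrak Y$.

In the same way $\mathfrak L$, viewed as a sheaf on $\mathbb P(\mathfrak E_m)$, is the cokernel of a map between twists of pullbacks of vector bundles on $\hat X$. So it is algebraic too. Flatness of the family, and invertibility and relative ampleness of the sheaf, hold over $D$. Hence they hold over a neighbourhood of $D$.
\end{proof}

We end by showing that the hypothesis on the rank cannot be weakened.

\begin{prop}\label{sharp}
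Let $X=A_{2,\Gamma}$ with $\Gamma$ neat, and let $\bar X$ be a smooth projective toroidal compactification. Then some line bundle on $\hat X$ is not the completion of a line bundle on any Zariski neighbourhood of $D$.
\end{prop}

\begin{proof}
The boundary of the minimal compactification has codimension $2$. So $X$ contains a smooth complete curve $Z$ that is cut out by two very ample divisors. Let $Z_m$ be its $m$-th thickening, and let $K$ be the canonical bundle of $\bar X$. The conormal bundle of $Z$ is negative, so $\chi(Z_m,K)\to-\infty$. By \cite[Thm.~1.1]{Fan25}, $X$ has coherent cohomological dimension at most $1$. Hence $H^1(X,K)$ surjects onto each $H^1(Z_m,K)$, and it is infinite dimensional.

It follows that $H^2_D(\bar X,K)$ is infinite dimensional. By formal duality \cite[Chap.~III, Thm.~3.3]{Har70}, so is $H^1(\hat X,\cO)$. Then so is $H^1(\hat X,\hat{\mathcal I})$, where $\mathcal I$ is the ideal of $D$. Since $D$ is connected and reduced, the exponential map embeds $H^1(\hat X,\hat{\mathcal I})$ in $\Pic(\hat X)$. Thus $\Pic(\hat X)$ is uncountable.

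On the other hand, $\Gamma$ has finite abelianization. So $H^1(\bar X,\cO)=0$ and $\Pic(\bar X)$ is countable. This group surjects onto the Picard group of every Zariski open subset of $\bar X$.
\end{proof}

\end{document}
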